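# Krein-like extensions and the sharp Weyl remainder for elliptic operators with Hölder coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a selfadjoint second-order elliptic operator on a compact $n$-dimensional manifold, the sharp form of Weyl's law is $N(t)=c_At^{n/2}+O(t^{(n-1)/2})$. It has been known for coefficients somewhat better than $C^1$. We show that for $n\ge2$ it holds for coefficients that need not be differentiable anywhere: Hölder continuity with exponent $r\ge0.97$ suffices. For each smaller $r$ the remainder is $O(t^{(n-\sigma)/2})$ with an explicit $\sigma>r$. For $r<\frac12$ the sharp form can fail.

The estimates hold on closed manifolds and, on bounded domains, for the Dirichlet and Neumann realizations, the Krein–von Neumann extension and all Krein-like extensions.

## 1. Introduction

Let $N(t;A)$ denote the number of eigenvalues $\le t$ of a selfadjoint second-order elliptic operator $A$ in dimension $n$. The remainder problem asks for which $\sigma$ one has
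$$N(t;A)-c_At^{n/2}=O(t^{(n-\sigma)/2})\quad\text{for }t\to\infty. \tag{1.1}$$
For smooth coefficients one can take $\sigma=1$, and the sphere shows that this is best possible in general. See Hörmander [H68], following Levitan and Avakumović, and Seeley [S80] for boundary problems.

Nonsmooth coefficients have been treated by regularization and microlocal analysis, notably by Zielinski [Z99], [Z02], Ivrii [I00], [I03], Bronstein and Ivrii [BI03], and Mikkelsen [M24]. The weakest hypothesis known to us that gives $\sigma=1$ is that of [BI03], where the first derivatives of the coefficients have a logarithmic modulus of continuity. For coefficients in the Hölder class $C^r$, $r\le1$, these methods give every $\sigma<r$.

Lipschitz regularity looks like a natural limit. Below it, the Hamiltonian vector field is only a distribution. Moreover, the pointwise bound for spectral clusters, on which the classical proofs rest, is then false; see Koch, Smith and Tataru [KST07]. We show that the eigenvalue count nevertheless keeps its sharp remainder.

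*Hölder coefficients.* Let $X$ be a smooth compact manifold of dimension $n\ge2$, possibly with boundary. Let $A$ be defined by a quadratic form and a density, so that in local coordinates
$$Au=-\rho^{-1}\sum\nolimits_{j,k}\partial_{x_j}(a_{jk}\partial_{x_k}u)\quad\text{in }L_2(\rho\,dx). \tag{1.2}$$
Here $a=(a_{jk})$ is real, symmetric and positive definite, $\rho>0$, and both are in $C^r$, $0<r<1$. A change of variables includes bounded $C^{1,r}$ domains in $\mathbb R^n$. The Weyl constant is $c_A=(2\pi)^{-n}\operatorname{vol}\{(x,\xi)\mid \xi\cdot a(x)\xi<\rho(x)\}$.

Our main result (Theorems 4.3 and 5.2) is that (1.1) holds with
$$\sigma=\sigma(r)=\min\Big\{1,\ \frac{97r}{97-3r}\Big\}, \tag{1.3}$$
on closed manifolds and for the Dirichlet and Neumann conditions. Thus $\sigma(r)>r$ always, and **the remainder is $O(t^{(n-1)/2})$ for $r\ge0.97$**, in particular for Lipschitz coefficients. The number $0.97$ is not claimed to be optimal. Proposition 4.4 shows that it cannot be replaced by a number below $\frac12$.

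The proof uses no parametrix. A trace identity, of the kind used by Harrell and Stubbe [HS97] for universal eigenvalue inequalities, bounds the deviation from Weyl's law by the *square* of the change of momentum along the quantum evolution. The force causing this change is unbounded, but it oscillates along most trajectories when $n\ge2$. We exploit this through an operator version of velocity averaging, valid in thin spectral windows. The idea of velocity averaging comes from kinetic theory [GLPS88], [DL89]; Champagnat and Jabin [CJ10] used averaging along trajectories for classical flows with rough forces.

Section 2 sets up a periodic model, Section 3 contains the averaging estimate, and Section 4 derives the remainder estimate on closed manifolds.

*Krein-like extensions.* Grubb [G12] studied the selfadjoint realizations $A_\alpha$, $\alpha\in\mathbb R$, with domains
$$D(A_\alpha)=\{v+\alpha A_\gamma^{-1}w+w\mid v\in D(A_{\min}),\ w\in Z\}. \tag{1.4}$$
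Here $A_\gamma$ is the Dirichlet realization and $Z=\ker A_{\max}$. The case $\alpha=0$ is the Krein–von Neumann extension; see also [G83], [AGMT10]. For smooth operators of order $2m$, she obtained Weyl's law for the eigenvalues tending to $+\infty$ with remainder $O(t^{(n-1+\varepsilon)/2m})$.

In Section 5 we treat the boundary, and show for $m=1$ that
$$N_+(t;A_\alpha)-c_At^{n/2}=O(t^{(n-\sigma(r))/2}). \tag{1.5}$$
So the $\varepsilon$ can be removed, already for coefficients in $C^{0.97}$. Operators of higher order are not treated here.

## 2. The periodic setting

From here through Corollary 4.2 we fix
$$r=0.97,\qquad s=0.93,\qquad c=0.032,$$
and note that $\frac12<s<2r-1$ and $c>1-r$.

Let $a(x)$ be a real symmetric $2\pi\mathbb Z^n$-periodic matrix with $a\ge C_0^{-1}$ and $\|a\|_{C^r}\le C_0$. The notation $\lesssim$ allows constants depending only on $n$ and $C_0$. For $0<h\le1$, consider in $L_2(\mathbb R^n)$ the operators
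$$\xi_j=hD_j,\qquad J=(1+|\xi|^2)^{1/2},\qquad H=\xi a\xi=\sum\nolimits_{j,k}\xi_ja_{jk}\xi_k .$$
The letter $\xi$ also denotes the corresponding Fourier variable. The operators $J$ and $(1+H)^{1/2}$ define uniformly equivalent norms on $H^1$. For $W\colon H^1\to H^{-1}$ we set $\|W\|_-=\|J^{-1}WJ^{-1}\|$.

All operators in the model commute with the translations by $2\pi\mathbb Z^n$. Such an operator $B$ has Bloch fibers $B(k)=e^{-ik\cdot x}Be^{ik\cdot x}$ acting in $L_2(\mathbb T^n)$, where $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$. We use the trace and norms
$$\tau(B)=h^n\int_{[0,1]^n}\operatorname{tr}B(k)\,dk,\qquad \|B\|_1=\tau(|B|),\qquad \|B\|_2=\tau(B^*B)^{1/2}.$$
Thus $h^{-n}\tau$ is the trace per period cell.

Define coefficients $b_\zeta$, $\zeta\in\mathbb Z^n$, by $Be^{ix\cdot\xi/h}=\sum_\zeta b_\zeta(\xi)e^{ix\cdot(\xi/h+\zeta)}$. Then
$$\|B\|_2^2=\sum\nolimits_\zeta\int|b_\zeta(\xi)|^2\,d\xi. \tag{2.1}$$
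The $\zeta$ with $b_\zeta\ne0$ are the *frequencies* of $B$; they add under composition. If they all satisfy $|\zeta|\lesssim1/\ell$, Bernstein's inequality for the trigonometric polynomial $y\mapsto e^{iy\cdot D}Be^{-iy\cdot D}$ gives
$$\|[\xi_j,B]\|\lesssim(h/\ell)\|B\|. \tag{2.2}$$

We write
$$\partial_jB=(ih)^{-1}[x_j,B],\qquad \|\partial B\|=\sum\nolimits_j\|\partial_jB\|,\qquad \|B\|_{(1)}=\|B\|+\|\partial B\|.$$
The derivation $\partial_j$ acts as $\partial/\partial\xi_j$ on the $b_\zeta$ and as $h^{-1}\partial/\partial k_j$ on the fibers. Since $\operatorname{tr}B(k)$ is periodic in $k$,
$$\tau\big(\partial_j(Bf(H))\big)=0\quad\text{for }f\in C_0^\infty(\mathbb R),\ \|B\|_{(1)}<\infty. \tag{2.3}$$
With $B^\mu=e^{-i\mu\cdot x}Be^{i\mu\cdot x}$ we also have
$$\|B^\mu-B\|\le h|\mu|\,\|\partial B\|. \tag{2.4}$$

Take a Littlewood–Paley decomposition $a=\sum_\ell a_\ell$, $\ell=1,\frac12,\frac14,\dots$. Here $\|a_\ell\|_\infty\lesssim\ell^r$, and the frequencies of $a_\ell$ satisfy $1/(2\ell)\le|\zeta|\le2/\ell$. The lower bound is omitted for $\ell=1$.

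**Lemma 2.1.** *One has $\|[a_\ell,B]\|\lesssim h\ell^{r-1}\|\partial B\|$ and $\|[a,B]\|\lesssim h^r\|B\|_{(1)}$.*

*Proof.* This is a standard operator Lipschitz estimate. Multiplying the kernel $B(x,x')$ by $\int\Phi_\mu(x)e^{-i\mu\cdot(x-x')}d\mu$ produces the operator $\int\Phi_\mu B^\mu d\mu$.

Let $\varphi\in C_0^\infty$ with $\varphi(0)=1$, and let $B'$ have kernel $\varphi((x-x')/\ell)B(x,x')$. By (2.4), $\|B-B'\|\lesssim(h/\ell)\|\partial B\|$. Taylor's formula gives
$$\varphi(u/\ell)\big(a_\ell(x)-a_\ell(x-u)\big)=\sum\nolimits_j u_j\Phi_j(x,u),$$
where $\Phi_j$ is supported in $|u|\lesssim\ell$ and $D_u^\beta\Phi_j=O(\ell^{r-1-|\beta|})$. A Fourier expansion in $u$ shows that $\|[a_\ell,B']\|\lesssim h\ell^{r-1}\|\partial B\|$. This proves the first estimate.

For the second, sum the first over $\ell\ge h$, and use $\|a_\ell\|_\infty\lesssim\ell^r$ for $\ell<h$. $\square$

Let $P=1_{[0,4]}(H)$. By the min-max principle, $\tau(P)\lesssim1$. Fix a large constant $M$ and a smooth function $\Pi$, $0\le\Pi\le1$, equal to $1$ for $|\xi|\le2M$ and to $0$ for $|\xi|\ge4M$. Define the operators
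$$\Pi=\Pi(\xi),\qquad \Pi'=\Pi(\xi/2),\qquad Q=1-\Pi(2\xi),\qquad p_j=\xi_j\Pi.$$
Then $\Pi\Pi'=\Pi$ and $1-\Pi=(1-\Pi)Q$.

**Lemma 2.2.** *For $M$ sufficiently large, $\|JQP\|\lesssim h^r$.*

*Proof.* Let $q=\|\xi QP\|$, so that $\|QP\|\le q/M$. For a unit vector $u\in\operatorname{ran}P$, Lemma 2.1 gives
$$C_0^{-1}\|\xi Qu\|^2\le(a\xi Qu,\xi Qu)=(QHu,Qu)+O(h^rq)\le4M^{-2}q^2+Ch^rq.$$
Take the supremum over $u$, with $M^2\ge8C_0$. $\square$

The velocity operators are
$$v_j=\partial_jH=\sum\nolimits_k(a_{jk}\xi_k+\xi_ka_{kj})=2\sum\nolimits_ka_{jk}\xi_k+W_j,\qquad W_j=\sum\nolimits_k[\xi_k,a_{kj}]. \tag{2.5}$$
Splitting $a$ at $\ell=h$ for the first estimate below, and using Lemma 2.1 for the second, we find
$$\|W_j\|_-\lesssim h^r,\qquad \|[H,p_j]\|_-\lesssim h^r,\qquad \|[H,\psi]\|_-\lesssim h\|\nabla\psi\|_\infty, \tag{2.6}$$
where $\psi$ is any periodic Lipschitz function.

We shall work in spectral windows of width $\eta\in[h,1]$ around the energy $1$. Fix $g\in C_0^\infty(\mathbb R)$, $0\le g\le1$, with $g=1$ on $[0,3]$ and $g=0$ on $[4,\infty)$. Put
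$$z=1+i\eta,\qquad G=g(H)(H-z)^{-1},\qquad T=h/\eta,$$
and define three seminorms:
$$m_\eta(B)=\eta^{1/2}\|BG\|_2,\qquad \langle W\rangle_\eta=\eta^{3/2}\|GWG\|_2,\qquad d_\eta(Y)=\eta^{1/2}\|J[Y,G]J\|_2 .$$
They measure, on the window, the size of $B$, the size of the average of $W$ over time $T$, and the change of $Y$ during time $T$. We abbreviate $m_\eta=m_\eta(I)$. Since $\|G\|\le1/\eta$ and $G=GP$, Lemma 2.2 gives
$$\langle B\rangle_\eta\le m_\eta(B)\le m_\eta\|B\|,\qquad \langle W\rangle_\eta\lesssim m_\eta\|W\|_-,\qquad \langle W-\Pi W\Pi\rangle_\eta\lesssim h^rm_\eta\|W\|_- . \tag{2.7}$$

**Lemma 2.3.** *If $Y$ and $Y^*$ are bounded in $L_2$ and in $H^1$, then*
$$d_\eta(Y)\lesssim\eta^{-1}\langle[H,Y]\rangle_\eta+(1+m_\eta)\|[H,Y]\|_- . \tag{2.8}$$

*Proof.* For $E,E'\ge0$, the scalar function $G$ satisfies
$$|G(E)-G(E')|\lesssim\frac{|E-E'|}{|E-z|\,|E'-z|},\qquad \frac{1+E}{|E-z|}\lesssim1+|G(E)|.$$
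Work in an eigenbasis of each fiber $H(k)$. Up to a constant, the entries of $(1+H)^{1/2}[Y,G](1+H)^{1/2}$ are then bounded by those of $(1+H)^{-1/2}[H,Y](1+H)^{-1/2}$ times $(1+|G(E)|)(1+|G(E')|)$. They vanish unless $\min\{E,E'\}\le4$. Summing the squares gives (2.8). $\square$

## 3. The averaging estimate

Let $\delta(\eta)=\sum_jd_\eta(p_j)$. We shall establish the property
$$\delta(\eta')\le(h/\eta')^s\quad\text{for all }\eta'\in[\eta,1] \tag{$*_\eta$}$$
by a continuity argument, down to $\eta$ of the order $h$. The first step shows that it allows estimates to be transferred from wide windows to thin ones.

**Lemma 3.1.** *Assume $(*_\eta)$, and let $\eta\le\eta_1\le1$.*

$1^\circ$ *One has $m_{\eta_1}\lesssim1$, and hence $\tau\big(1_{[1-\eta_1,1+\eta_1]}(H)\big)\lesssim\eta_1$.*

$2^\circ$ *If $\|B\|\le1$ and $\|\partial B\|\le K$, $K\ge1$, then*
$$m_\eta(B)\lesssim m_{\eta_1}(B)+(h/\eta)^s+\big(K\eta_1\log(2/\eta_1)\big)^{1/2}. \tag{3.1}$$

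*Proof.* In the calculation we let $\eta$ vary over the interval where the bound on $\delta$ holds. Let $F=B^*B$ and $y(\eta)=m_\eta(B)$. Then
$$y^2=\operatorname{Im}\tau\big(Fg(H)^2(H-z)^{-1}\big),\qquad (y^2)'=\operatorname{Re}\tau(FG^2).$$
The operator $\partial_jg(H)$ is bounded uniformly in $h$, by the Helffer–Sjöstrand formula. Apply (2.3) to $Fp_j\,g(H)(H-z)^{-1}g(H)$. This gives
$$\sum\nolimits_j\tau(Fp_jGv_jG)=O(K\|G\|_1).$$

Now interchange $p_j$ with the first factor $G$. Since $\|GF\|_2\le\|BG\|_2$, the error is
$$\Big|\sum\nolimits_j\tau(F[p_j,G]v_jG)\Big|\le\sum\nolimits_j\|[p_j,G]J\|_2\,\|J^{-1}v_jP\|\,\|GF\|_2\lesssim\eta^{-1}\delta(\eta)\,y.$$
By (2.5), (2.6) and Lemma 2.2, $\sum_jPp_jv_jP=2HP+O(h^r)$ in operator norm. Moreover, $HG^2=zG^2+g(H)G$. Therefore
$$|(y^2)'|\lesssim\eta^{-1}(h/\eta)^sy+\eta^{-1}h^ry^2+K\|G\|_1. \tag{3.2}$$

For $B=I$, use $\|G\|_1\le\|G\|_2\|P\|_2\lesssim\eta^{-1/2}y$ and divide by $y$. We have $y(1)\lesssim1$ and $h^r\log(1/h)\lesssim1$, so Gronwall's inequality gives $1^\circ$.

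A dyadic decomposition of the spectrum now gives $\|G\|_1\lesssim\log(2/\eta)$. For general $B$ we have $y\lesssim1$, so the second term in (3.2) is dominated by the first. Let $\bar y$ be the maximum of $y$ on $[\eta,\eta_1]$. Integration gives
$$\bar y^2\le y(\eta_1)^2+C(h/\eta)^s\bar y+CK\eta_1\log(2/\eta_1),$$
which implies (3.1). $\square$

The next lemma is the essential use of the hypothesis $n\ge2$. It expresses that a thin slab meets only a small part of a sphere.

**Lemma 3.2.** *Let $b\in H^1(\mathbb R^n)$ be supported in a fixed ball. For $0<\theta,\eta\le1$, and uniformly in $\xi_0\in\mathbb R$,*
$$\int\frac{|b(\xi)|^2}{1+\theta^{-2}(\xi_1-\xi_0)^2}\,\frac{\eta\,d\xi}{(|\xi|^2-1)^2+\eta^2}\lesssim(\theta^{7/15}+\eta)\|b\|_{H^1}^2 .$$

*Proof.* The region $|\xi|\le\frac12$ contributes $O(\eta)\|b\|^2_{L_2}$. The rest is covered by the sets $\xi_1^2+\xi_j^2\ge1/(4n)$, $2\le j\le n$. On such a set, fix the other variables and use polar coordinates in the $(\xi_1,\xi_j)$-plane.

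On each circle that occurs, the set $|\xi_1-\xi_0|\le u$ has length $O(u^{1/2})$. The weight $(1+\theta^{-2}(\xi_1-\xi_0)^2)^{-1}\le1$ therefore has integral $O(\theta^{1/2})$ over the circle, and $L_{15/14}$-norm $O(\theta^{7/15})$. The trace map from $H^1(\mathbb R^2)$ to $L_{30}$ of the circle is uniformly bounded.

Apply Hölder's inequality on the circle. The remaining radial integral is at most $\pi/2$, and integration in the other variables completes the proof. $\square$

For dyadic $\ell\le1$, let $\mathcal B_\ell$ be the class of operators with $\|B\|_{(1)}<\infty$ whose frequencies satisfy $1/(4\ell)\le|\zeta|\le4/\ell$.

**Proposition 3.3.** *There is a $T_1=T_1(n,C_0)>0$ such that, when $(*_\eta)$ holds and $T=h/\eta\le T_1$,*
$$\langle\Pi B\Pi\rangle_\eta\lesssim(\ell/T^2)^c\|B\|_{(1)}\quad\text{for all dyadic }\ell\text{ and all }B\in\mathcal B_\ell. \tag{3.3}$$

*Proof.* We have $\Pi B\Pi=0$ unless $\ell\gtrsim h$. Hence, for fixed $h$ and $\eta$, the best constant $\Lambda$ in (3.3) is finite. For $\ell\ge T^2$, (3.3) follows from (2.7) and Lemma 3.1. We can thus assume that $h\lesssim\ell\le T^2$ and $\|B\|_{(1)}=1$. Set
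$$\theta=\ell^{0.3},\qquad L=\ell^{1/2},\qquad t_0=\ell/\theta.$$

*Step 1: Localization and averaging with frozen coefficients.* Let $B^\circ=\int\varphi(\mu)(\Pi B\Pi)^{\theta\mu/h}d\mu$, where $\varphi\in C_0^\infty$ has integral $1$. Then
$$\|B^\circ-\Pi B\Pi\|\lesssim\theta,\qquad \|B^\circ\|_{(1)}\lesssim1,\qquad \|\partial_j\partial_kB^\circ\|\lesssim\theta^{-1}.$$

Fix a Schwartz function $\phi_*\ge0$, $\phi_*\not\equiv0$, whose Fourier transform is supported in the unit ball. Let $\phi$ be the periodization of $\phi_*(x/L)$. For $y\in\mathbb T^n$, put $\phi_y(x)=\phi(x-y)$ and $d\omega(y)=dy/\int_{\mathbb T^n}\phi^3$. The total mass of $\omega$ is $O(L^{-n})$, and, uniformly in $x$,
$$\int\big(1+L^{-2r}|a(x)-a(y)|^2\big)\big(\phi_y(x)^2+L^2|\nabla\phi_y(x)|^2\big)\,d\omega(y)\lesssim1. \tag{3.4}$$
Integrals in $y$ will be estimated by the Cauchy–Schwarz inequality and (3.4). For example, $\|\int\phi_yC_y\phi_y\,d\omega\|\lesssim\sup_y\|C_y\|$.

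Let $B_y=\phi_yB^\circ$. The kernel of $\int\phi_yB_y\phi_y\,d\omega$ is that of $B^\circ$ times a trigonometric polynomial in $x-x'$. This polynomial has value $1$ at $0$, degree $\le1/L$, and coefficients $O(L^n)$. So by (2.4),
$$\Big\|\Pi B\Pi-\int\phi_yB_y\phi_y\,d\omega\Big\|\lesssim\theta+h/L. \tag{3.5}$$

With the constant-coefficient operators $H_y=\xi a(y)\xi$, define
$$S_y=\frac1{t_0}\int_0^\infty e^{-t/t_0}\,e^{itH_y/h}B_ye^{-itH_y/h}\,dt,\qquad S=\int\phi_yS_y\phi_y\,d\omega.$$
Integration by parts gives
$$B_y=S_y-\frac{it_0}h[H_y,S_y]. \tag{3.6}$$
The frequencies of $B_y$ and $S_y$ are of size comparable to $1/\ell$. Their kernels in the Fourier representation are supported in a fixed bounded set in both $\xi$-variables, so factors $J$ on either side are harmless.

When $\partial_j$ is applied to $e^{itH_y/h}B_ye^{-itH_y/h}$, the operator $B_y$ is replaced by $\partial_jB_y+2ith^{-1}\sum_ka_{jk}(y)[\xi_k,B_y]$. By (2.2), therefore,
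$$\|\partial^\beta S_y\|+\|\partial^\beta S\|\lesssim\theta^{-|\beta|}\quad\text{for }|\beta|\le2. \tag{3.7}$$

*Step 2: The averaged operator is small.* We claim that
$$m_\eta(S)\lesssim\ell^c. \tag{3.8}$$
First consider a window $\eta'$ with $\ell^{0.48}\le\eta'\le\ell^{0.4}$, and denote the associated objects by $z'$, $G'$. From
$$(H_y-z')\phi_y=\phi_y(H-z')+[H,\phi_y]-\xi(a-a(y))\xi\,\phi_y$$
we obtain $\|J^{-1}(H_y-z')\phi_yG'\|\lesssim1+(h/L+L^r)/\eta'\lesssim1$. Consequently,
$$m_{\eta'}(S)^2\lesssim\eta'\int\|S_y\phi_yG'\|_2^2\,d\omega\lesssim L^{-n}\sup_y\eta'\|S_y(H_y-z')^{-1}\|_2^2. \tag{3.9}$$

If $B_y$ has coefficients $b_\zeta$, then $S_y$ has coefficients
$$\frac{b_\zeta(\xi)}{1-it_0\big(2\zeta\cdot a(y)\xi+h\zeta\cdot a(y)\zeta\big)}.$$
Here $t_0|\zeta|$ is comparable to $1/\theta$. After the substitution $\xi\mapsto a(y)^{1/2}\xi$ and a rotation, Lemma 3.2 applies to each $b_\zeta$. By (2.1) and the bounded Fourier support,
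$$\sum\nolimits_\zeta\|b_\zeta\|_{H^1}^2=\|\phi_yB^\circ\|_2^2+\sum\nolimits_j\|\phi_y\partial_jB^\circ\|_2^2\lesssim\int_{\mathbb T^n}\phi^2\lesssim L^n.$$
Thus (3.9) gives $m_{\eta'}(S)\lesssim\kappa$, where $\kappa=\theta^{7/30}=\ell^{0.07}$.

Now let $\eta_2=\kappa^{-1/s}\eta$. Since $\eta=h/T\lesssim\ell^{1/2}$, we have $\eta_2\le\ell^{0.4}$ when $T_1$ is small. Also $(h/\eta_2)^s\le\kappa$. If $\eta_2\ge\ell^{0.48}$, we have just shown that $m_{\eta_2}(S)\lesssim\kappa$. Otherwise the same bound follows from (3.1) at $\eta_2$, with $\eta_1=\ell^{0.48}$ and $K=\theta^{-1}$.

Finally, $\eta/|E-1-i\eta|$ is nondecreasing in $\eta$, so
$$m_\eta(S)\le(\eta_2/\eta)^{1/2}m_{\eta_2}(S)\lesssim\kappa^{1-1/(2s)}.$$
Since $0.07(1-1/1.86)>0.032$, this proves (3.8).

*Step 3: Return to the true operator.* We have
$$[H,\phi_yS_y\phi_y]-\phi_y[H_y,S_y]\phi_y=[H,\phi_y]S_y\phi_y+\phi_yS_y[H,\phi_y]+\phi_y[H-H_y,S_y]\phi_y,$$
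where
$$[H-H_y,S_y]=[\xi,S_y](a-a(y))\xi+\xi(a-a(y))[\xi,S_y]+\xi[a,S_y]\xi.$$
Integrate in $y$, and use (3.4) and (2.2). The terms containing $[H,\phi_y]$ are $O(h/L)$ in the norm $\|\cdot\|_-$, and those containing $[\xi,S_y]$ are $O(hL^r/\ell)$.

Moreover, $G[H,S]G=g(H)SG-GSg(H)$, so $\langle[H,S]\rangle_\eta\lesssim\eta=h/T$. It now follows from (3.5), (3.6) and (3.8) that
$$\langle\Pi B\Pi\rangle_\eta\lesssim\ell^c+\theta+\frac hL+\frac{t_0}T+\frac{t_0}L+\frac{L^r}\theta+t_0\langle V\rangle_\eta\lesssim\ell^c+t_0\langle V\rangle_\eta, \tag{3.10}$$
where
$$V=\sum\nolimits_{\ell'}V_{\ell'},\qquad V_{\ell'}=\frac1h\int\phi_y\,\xi[a_{\ell'},S_y]\xi\,\phi_y\,d\omega.$$

*Step 4: The finer scales.* Lemma 2.1 and (3.7) give
$$\|V\|_-\lesssim h^{r-1}\theta^{-1},\qquad \|\Pi'V_{\ell'}\Pi'\|\lesssim(\ell')^{r-1}\theta^{-1},\qquad \|\Pi'V_{\ell'}\Pi'\|_{(1)}\lesssim(\ell')^{r-1}\theta^{-2}.$$
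By (2.7), $\langle V-\Pi V\Pi\rangle_\eta\lesssim h^{2r-1}\theta^{-1}\le\theta^{-1}$. The terms with $\ell'>\ell/32$ contribute $O(\ell^{r-1}\theta^{-1})$ to $\langle\Pi V\Pi\rangle_\eta$.

The frequencies of $V_{\ell'}$ lie within $7/\ell$ of those of $a_{\ell'}$. Hence $\Pi'V_{\ell'}\Pi'\in\mathcal B_{\ell'}$ for $\ell'\le\ell/32$. By the definition of $\Lambda$, these terms contribute at most
$$C\Lambda\sum_{\ell'\le\ell/32}(\ell'/T^2)^c(\ell')^{r-1}\theta^{-2}\lesssim\Lambda(\ell/T^2)^c\ell^{r-1}\theta^{-2};$$
here we use that $c>1-r$.

Since $\ell^r\theta^{-2}=\ell^{0.37}$ and $\ell^r\theta^{-3}=\ell^{0.07}$, (3.10) becomes
$$\langle\Pi B\Pi\rangle_\eta\le C\ell^c+C\ell^{0.07}\Lambda(\ell/T^2)^c.$$
Thus $\Lambda\le C+CT_1^{0.14}\Lambda$, which bounds $\Lambda$ when $T_1$ is small. $\square$

We can now close the continuity argument.

**Theorem 3.4.** *There is a $T_0=T_0(n,C_0)\in(0,1]$ such that $(*_\eta)$ holds whenever $h/T_0\le\eta\le1$.*

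*Proof.* Assume $(*_\eta)$, with $T\le T_1$. We have $h^{-1}[H,p_j]=\sum_\ell F_\ell$, where $F_\ell=h^{-1}\xi[a_\ell,p_j]\xi$. By Lemma 2.1, $\|\Pi'F_\ell\Pi'\|_{(1)}\lesssim\ell^{r-1}$, and this operator is in $\mathcal B_\ell$ for $\ell<1$. By (2.6), (2.7) and Proposition 3.3,
$$h^{-1}\langle[H,p_j]\rangle_\eta\lesssim h^{2r-1}+\sum\nolimits_\ell\ell^{r-1}\min\{1,(\ell/T^2)^c\}\lesssim T^{2r-2}.$$
Lemma 2.3 then gives $\delta(\eta)\lesssim T^{2r-1}+h^r\lesssim T^{2r-1}$. Since $2r-1>s$, we obtain $\delta(\eta)\le\frac12T^s$ for $T\le T_0$, if $T_0$ is small.

At $\eta=1$, (2.6)–(2.8) give $\delta(1)\lesssim h^r$, so $(*_1)$ holds for small $h$. As $\delta$ is continuous in $\eta$, the property persists down to $\eta=h/T_0$. $\square$

## 4. The remainder question

We turn Theorem 3.4 into information on the spectrum. Let
$$\mathcal Lf(E)=2Ef'(E)+nf(E).$$
The Weyl measure $E^{n/2-1}dE$ annihilates the functions $\mathcal Lf$. The next proposition shows that the spectral measure of $H$ nearly does so. Let $\psi\ge0$ be a periodic function with Lipschitz norm at most $C_0$.

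**Proposition 4.1.** *Let $h/T_0\le\eta\le1$. Let $f\in C^\infty([0,\infty))$ vanish for $|E-1|>\eta$, with $|f^{(k)}|\le\eta^{-k}$ for $k\le3$. Then*
$$|\tau(\psi\,\mathcal Lf(H))|\lesssim T^{2s}+h. \tag{4.1}$$

*Proof.* Put $Y_j=\psi p_j$. We first show that
$$\eta^{1/2}\|J[Y_j,G]J\|_2\lesssim T^s,\qquad \eta^{1/2}\|J^{-1}[v_j,G]J^{-1}\|_2\lesssim T^s. \tag{4.2}$$
By (2.6)–(2.8), $d_\eta(\psi)\lesssim T\|\nabla\psi\|_\infty$. The first bound follows from this, Theorem 3.4 and Leibniz' rule.

For the second, split $a$ at $\ell=T$ into a part with Lipschitz constant $O(T^{r-1})$ and a part of size $O(T^r)$. This gives $\eta^{1/2}\|[a,G]\|_2\lesssim T^r$. By Theorem 3.4 and Lemma 2.2, $\eta^{1/2}\|[\xi_k,G]\|_2\lesssim T^s+h^r$. Leibniz' rule applied to (2.5) completes the proof of (4.2).

In an eigenbasis of $H(k)$, the entries of $\partial_jf(H)$ are those of $v_j$ times the divided differences of $f$ (the Daleckii–Krein formula). Hence (2.3) gives
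$$\tau\big((\partial_jY_j)f(H)\big)+\tfrac12\tau\big((Y_jv_j+v_jY_j)f'(H)\big)=h^n\int\sum_{\mu,\nu}(Y_j)_{\mu\nu}(v_j)_{\nu\mu}\,q_f(E_\mu,E_\nu)\,dk, \tag{4.3}$$
where
$$q_f(E,E')=\frac{f'(E)+f'(E')}2-\frac{f(E)-f(E')}{E-E'}.$$
The function $q_f$ vanishes unless one of its arguments is in $I=[1-\eta,1+\eta]$. In that case,
$$|q_f(E,E')|\lesssim\frac1\eta\min\Big\{1,\frac{|E-E'|^2}{\eta^2}\Big\},\qquad |G(E)-G(E')|\gtrsim\frac1\eta\min\Big\{1,\frac{|E-E'|}\eta\Big\}.$$
Thus $|q_f|\lesssim\eta|G(E)-G(E')|^2$. Apply the Cauchy–Schwarz inequality, with weights $(1+E_\mu)^{\pm1/2}(1+E_\nu)^{\pm1/2}$. By (4.2), the right-hand side of (4.3) is $O(T^{2s})$.

It remains to identify the left-hand side, summed over $j$. By Lemma 3.1, $\|f(H)\|_1+\|f'(H)\|_1\lesssim1$. If $b(\xi)$ is bounded and vanishes for $|\xi|\le2M$, then $b=QbQ$. Lemma 2.2 and $\|[\psi,Q]\|\lesssim h$ then give
$$\|P\psi b(\xi)P\|\lesssim h^{2r}\le h. \tag{4.4}$$
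With $b=\sum_j\partial_jp_j-n$, this shows that the first term is $n\tau(\psi f(H))+O(h)$.

For the second term, (2.5) gives, with an error measured in $\|\cdot\|_-$,
$$\tfrac12\sum\nolimits_j(Y_jv_j+v_jY_j)=\psi\Pi H+H\psi\Pi+\tfrac12\sum\nolimits_j[Y_j,W_j]+O(h).$$
By (4.4), the first two terms contribute $2\tau(\psi Hf'(H))+O(h)$. Finally, $|f'(E)-f'(E')|\lesssim|G(E)-G(E')|$, and this difference vanishes unless $E$ or $E'$ is in $I$. So
$$|\tau([Y_j,W_j]f'(H))|=|\tau(W_j[f'(H),Y_j])|\lesssim\|W_j\|_-\|1_I(H)\|_2\|J[Y_j,G]J\|_2\lesssim h^rT^s\le T^{2s}.\quad\square$$

**Corollary 4.2.** *There is a constant $c_\psi$ such that $\tau(\psi1_{[0,1]}(H))=c_\psi+O(h)$. Both $c_\psi$ and the implied constant are bounded in terms of $n$ and $C_0$.*

*Proof.* We can assume that $h\le T_0$. Choose a smooth $\beta$ with $\beta(u)+\beta(-u)=1$ and $\beta(u)=0$ for $u\ge\frac12$. Set $\beta_\eta(E)=\beta((E^{n/2}-1)/\eta)$. Then $\beta_\eta-\beta_{\eta/2}=\mathcal Lf_\eta$, where
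$$f_\eta(E)=\tfrac12E^{-n/2}\int_0^E(\beta_\eta-\beta_{\eta/2})(u)\,u^{n/2-1}du.$$
The symmetry of $\beta$ shows that $f_\eta$ is supported in $|E-1|\le\eta/2$, and $|f_\eta^{(k)}|\lesssim\eta^{1-k}$ for $k\le3$. Hence (4.1) gives
$$|\tau(\psi(\beta_\eta-\beta_{\eta/2})(H))|\lesssim h(h/\eta)^{2s-1}+h\eta.$$
Because $2s>1$, the sum over dyadic $\eta\in[h/T_0,1]$ is $O(h)$. At the last scale, replacing $\beta_\eta$ by $1_{[0,1]}$ costs $O(h)$, by Lemma 3.1. Thus
$$\tau(\psi1_{[0,1]}(H))=\Phi(h)+O(h),\qquad \Phi(h)=\tau(\psi\beta_1(H)).$$
Since $H$ is proportional to $h^2$ and $\tau$ to $h^n$, we have $h\Phi'(h)=\tau(\psi\mathcal L\beta_1(H))$. This is $O(h)$ by (4.1) with $\eta=1$. So $\Phi(h)=c_\psi+O(h)$. $\square$

From now on $r\in(0,1)$ is arbitrary, and $r_0=0.97$.

**Theorem 4.3.** *Let $A$ be as in (1.2), with $C^r$ coefficients, on a closed manifold of dimension $n\ge2$. Then (1.1) holds with $\sigma=\sigma(r)$.*

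*Proof.* First let $r\ge r_0$. Write $t=\lambda^2$.

*Reduction to $\rho=1$.* Take a sufficiently small coordinate ball, dilate it, and normalize $\rho$ by a constant factor. We can then assume that $\rho$ agrees there with a periodic function of mean $1$ that is close to $1$ in $C^{r_0}$.

As in Dacorogna and Moser [DM90], we remove the density by a change of variables. The map $u\mapsto\det(I+\nabla^2u)-1$ acts from $C^{2,r_0}(\mathbb T^n)$ to $C^{r_0}(\mathbb T^n)$, both taken with mean zero. Its derivative at $0$ is the isomorphism $\Delta$. So $\det(I+\nabla^2u)=\rho$ has a small solution. In the $C^{1,r_0}$ coordinates $x+\nabla u$ we have $A=DaD$ with $a\in C^{r_0}$. Extend $a$ from a smaller ball to a periodic matrix as in Section 2.

*Comparison with the periodic model.* Let $\psi\ge0$ be a Lipschitz function with compact support in that ball. Put
$$N_\psi(\lambda)=\operatorname{Tr}\big(\psi^{1/2}1_{[0,\lambda^2]}(A)\psi^{1/2}\big),$$
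and define $N_\psi^0$ similarly for the periodic operator on $\mathbb R^n$. By Corollary 4.2, $N_\psi^0(\lambda)=c_\psi\lambda^n+O((1+\lambda)^{n-1})$.

Let $\nu$ and $\nu^0$ be the even positive measures giving $[-\lambda,\lambda]$ the masses $N_\psi(\lambda)$ and $N_\psi^0(\lambda)$. The wave equation has finite propagation speed, by the energy estimate, which requires no smoothness of the coefficients. Hence the Fourier transforms of $\nu$ and $\nu^0$ agree near $0$.

Choose an even Schwartz function $\chi>0$ with integral $1$ and with Fourier transform supported sufficiently near $0$. Then $\chi*\nu=\chi*\nu^0=O((1+|\lambda|)^{n-1})$. Consequently, both measures have mass $O((1+|\lambda|)^{n-1})$ on $[\lambda,\lambda+1]$, and
$$N_\psi(\lambda)=\int_{-\lambda}^\lambda\chi*\nu+O(\lambda^{n-1})=N_\psi^0(\lambda)+O(\lambda^{n-1})=c_\psi\lambda^n+O(\lambda^{n-1}),\qquad\lambda\ge1. \tag{4.5}$$
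Summing over a partition of unity gives $N(\lambda^2;A)=C\lambda^n+O(\lambda^{n-1})$. The leading-order Weyl law for continuous coefficients [BS79] identifies $C$ as $c_A$.

*The case $r<r_0$.* The constant in (4.5) depends only on the local ellipticity bounds, the local $C^{r_0}$ bounds, and the Lipschitz norm of $\psi$. Mollify the coefficients and the density at scale $\ell$. This changes the eigenvalues and the Weyl constant by factors $1+O(\ell^r)$.

The new coefficients have $C^{r_0}$ norm $O(\ell^{r-r_0})$. They are therefore bounded in $C^{r_0}$ after balls of radius $L=\ell^{1-r/r_0}$ are dilated to unit size. Applying (4.5) to $O(L^{-n})$ such balls, we get, for $\lambda L\ge1$,
$$|N(\lambda^2;A)-c_A\lambda^n|\le C(\lambda^n\ell^r+\lambda^{n-1}/L).$$
Choose $\ell$ such that $\lambda L=\ell^{-r}$. Then $\ell^r=\lambda^{-\sigma}$ with $\sigma=r/(1+r-r/r_0)=\sigma(r)$. $\square$

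The following example shows that some Hölder regularity is necessary.

**Proposition 4.4.** *For $0<r<\frac12$ and $n\ge2$, there is an operator (1.2) on $\mathbb T^n$ with $C^r$ coefficients for which (1.1) fails for every $\sigma>2r$.*

*Proof.* Let $b(x_1)=b_0+\sum_{j\ge1}2^{-jr}\cos(2^jx_1)$, with $b_0$ so large that $b>0$. This function is in $C^r$. Put
$$A_1=D_1b^{-2}D_1,\qquad A=A_1+D_2^2+\dots+D_n^2.$$
Suppose that (1.1) holds with some $\sigma\in(0,1)$. Take Laplace transforms and separate variables. With integrals over a period, this gives successively
$$\operatorname{Tr}e^{-uA_1}=(4\pi u)^{-1/2}\!\int b+O(u^{(\sigma-1)/2})\quad(u\to0),$$
$$2\kappa\operatorname{Tr}(A_1+\kappa^2)^{-1}=\int b+O(\kappa^{-\sigma})\quad(\kappa\to\infty).$$

Let $e^{\pm\Gamma(\kappa)}$ be the Floquet multipliers of $(A_1+\kappa^2)w=0$. By Hadamard factorization of the Hill discriminant, $2\kappa\operatorname{Tr}(A_1+\kappa^2)^{-1}$ is the derivative of $\log(2\cosh\Gamma-2)$. Hence $\Gamma=\kappa\int b+O(\kappa^{1-\sigma})$.

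The substitution $m=\kappa b^2w/w'$ gives the Riccati equation $m'=\kappa(b^2-m^2)$. Its flow preserves $[\min b,\max b]$, so it has a periodic solution with values there. For this solution $\Gamma=\kappa\int m$. Integrating $m'/m$ gives $\int b^2/m=\int m$, and therefore
$$\frac12\int\frac{(m-b)^2}m=\int(m-b)=O(\kappa^{-\sigma}).$$
Thus $\|m-b\|_{L_2}=O(\kappa^{-\sigma/2})$, and the equation gives $\|m'\|_{L_2}=O(\kappa^{1-\sigma/2})$. With $\kappa=2^j$, the Fourier coefficient of $b$ at $2^j$ is then $O(2^{-j\sigma/2})$. This forces $\sigma\le2r$. $\square$

## 5. Boundary problems, Krein-like extensions and their spectral asymptotics

Now let $X=\overline\Omega$ be connected, with nonempty boundary $\Sigma$. Let $\mathfrak a$ be the form of $A$. The Dirichlet realization $A_\gamma$ and the Neumann realization $A_\nu$ have form domains $H_0^1(\Omega)$ and $H^1(\Omega)$. Constants may now depend on $A$ and $X$.

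**Lemma 5.1.** *After a $C^{1,r}$ change of variables, $A$ extends by reflection to an operator $\widetilde A$ with $C^r$ coefficients on the double of $X$. Consequently,*
$$N(t;A_\gamma)+N(t;A_\nu)=2c_At^{n/2}+O(t^{(n-\sigma(r))/2}). \tag{5.1}$$

*Proof.* Use smooth collar coordinates $(x',x_n)\in\Sigma\times[0,1)$. The conormal direction along $\Sigma$ is spanned by $\partial_{x_n}+V$, where $V$ is a tangential $C^r$ vector field. Let $V_u$ be its mollification at scale $u$. For a cutoff $\chi$ equal to $1$ near $0$, and a smooth exponential map on $\Sigma$, define
$$\Psi(x',x_n)=\big(\exp_{x'}(x_n\chi(x_n/u_0)V_{x_n}(x')),\,x_n\big).$$
The first derivatives of $x_nV_{x_n}$ are locally convolutions of $C^r$ functions with kernels dilated by $x_n$, so they are in $C^r$. For small $u_0$, each tangential map is $C^1$-close to the identity. Thus $\Psi$ is a $C^{1,r}$ diffeomorphism. It fixes $\Sigma$, and takes $\partial_{x_n}$ to $\partial_{x_n}+V$ there.

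In the new coordinates, $a_{jn}=0$ on $\Sigma$ for $j<n$. Extend these coefficients oddly, and the other coefficients and $\rho$ evenly. The extensions are in $C^r$. The odd and even eigenfunctions of $\widetilde A$ are the Dirichlet and Neumann eigenfunctions, so Theorem 4.3 gives (5.1). $\square$

To separate the two counting functions, we show that $O(t^{(n-1)/2})$ linear conditions make a function of energy $\le t$ small near $\Sigma$. For small $h$, set
$$\kappa=h^{r/4},\qquad \varepsilon=h^{3r/4},\qquad U=\{|x_n|<3\kappa h\},\qquad \|u\|_{h,U}=\|u\|_{L_2(U)}+\|h\nabla u\|_{L_2(U)}.$$
Note that $\varepsilon^2\le h^{\sigma(r)}$. Let $\chi_h(x_n)$ be a cutoff that is $0$ for $|x_n|\le\kappa h$ and $1$ for $|x_n|\ge2\kappa h$, with derivative $O(1/(\kappa h))$.

**Theorem 5.2.** *The estimate (1.1) holds with $\sigma=\sigma(r)$ for both $A_\gamma$ and $A_\nu$.*

*Proof.* Write $H=h^2\widetilde A$ and $P=1_{[0,1]}(H)$. We first construct a subspace $\mathcal V_h\subset\operatorname{ran}P$ of codimension $O(h^{1-n})$ such that
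$$\|u\|_{h,U}+\|Hu\|_{h,U}\le Ch^r\|u\|\quad\text{for }u\in\mathcal V_h. \tag{5.2}$$

Let $\varphi$ be a member of a smooth partition of unity near $\Sigma$. It is supported in a coordinate patch, which we regard as a subset of $\mathbb T^n$. Let $Q$ be as in Section 2, and $q=\|\xi Q\varphi P\|$. The commutators $[a,Q]$ and $[\rho,Q]$ are $O(h^r)$. Testing the equation $\xi a\xi u=\rho Hu$ with $\varphi Q^2\varphi u$ therefore gives, for unit vectors $u\in\operatorname{ran}P$,
$$(a\xi Q\varphi u,\xi Q\varphi u)=(\rho Q\varphi Hu,Q\varphi u)+O(h^rq).$$
As in Lemma 2.2, it follows that $q=O(h^r)$ when $M$ is large.

The function $u_0=(1-Q)\varphi u$ is a trigonometric polynomial of degree $O(1/h)$. The conditions $D_n^ju_0|_{x_n=0}=0$, $0\le j\le4$, thus amount to $O(h^{1-n})$ linear equations. When they hold, Taylor's formula and Bernstein's inequality give $\|u_0\|_{h,U}\le C\kappa^4\|u\|=Ch^r\|u\|$. Imposing them on $u$ and on $Hu$, for each $\varphi$, we obtain (5.2).

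Now let $u\in\mathcal V_h$ be even, and work on $\Omega$. Put $\mathfrak q(u)=h^2\mathfrak a(u,u)-\|u\|^2$ and $w=(1-\chi_h)u$. Then $\|w\|+\|h\nabla w\|\le C\varepsilon\|u\|$ by (5.2), and $\|(H-1)u\|^2\le-\mathfrak q(u)$ by the spectral theorem. Hence
$$\mathfrak q(u-w)\le\mathfrak q(u)+2|\mathfrak q(u)|^{1/2}\|w\|+\mathfrak q(w)\le C\varepsilon^2\|u\|^2.$$
Here $u-w\in H_0^1(\Omega)$ and $\|u-w\|\ge\frac12\|u\|$. With $t=h^{-2}$, the min-max principle gives
$$N(t;A_\gamma)\le N(t;A_\nu)\le N\big(t(1+C\varepsilon^2);A_\gamma\big)+Ch^{1-n}.$$
Together with (5.1), this proves the theorem. $\square$

**Remark 5.3.** By Dirichlet–Neumann bracketing, the same estimate holds for every closed form domain between $H_0^1$ and $H^1$, including arbitrary mixed boundary conditions. It also holds for piecewise $C^r$ coefficients with jumps across disjoint closed $C^{1,r}$ hypersurfaces in $\Omega$.

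We turn to the Krein-like extensions. For nonsmooth coefficients, $A$ need not map $C_0^\infty(\Omega)$ into $L_2(\Omega)$, so we define the minimal operator through the nullspace. Let
$$Z=\{w\in L_2(\Omega)\cap H^1_{\rm loc}(\Omega)\mid Aw=0\},\qquad R=Z^\perp,$$
with orthogonal projections $\operatorname{pr}_Z$ and $\operatorname{pr}_R$. The space $Z$ is closed, by Caccioppoli's inequality. Let $A_{\min}$ be the restriction of $A_\gamma$ to $A_\gamma^{-1}R$, and $A_{\max}=A_{\min}^*$. Since $Z\cap H_0^1=\{0\}$, the operator $A_{\min}$ is densely defined, and $A_\gamma$ is its Friedrichs extension. For smooth coefficients these are the usual operators.

Define $A_\alpha$ as the restriction of $A_{\max}$ to (1.4). As in [G12], one reads off from the domain that
$$A_\alpha^{-1}=A_\gamma^{-1}+\alpha^{-1}\operatorname{pr}_Z\quad(\alpha\ne0),\qquad (A_0|_R)^{-1}=\operatorname{pr}_RA_\gamma^{-1}|_R,\qquad \ker A_0=Z. \tag{5.3}$$
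So the spectrum of $A_\alpha$ is discrete outside $\{\alpha\}$. Fix $t_1>\max\{\alpha,0\}$, and let $N_+(t;A_\alpha)$ be the number of eigenvalues in $(t_1,t]$. For $b\ge0$, let $n_b(t)$ be the number of eigenvalues $\ge1/t$ of $\operatorname{pr}_R(A_\gamma+b)^{-1}|_R$.

**Proposition 5.4.** *For each $b\ge0$, $n_b(t)=c_At^{n/2}+O(t^{(n-\sigma(r))/2})$.*

*Proof.* Since $n_b(t)\le N(t;A_\gamma)$, only a lower bound is needed. Let $H=h^2A_\gamma$.

Take an odd $u\in\mathcal V_h$, restrict it to $\Omega$, and put $f=Hu$. For $w\in Z$ we have $\mathfrak a(\chi_hu,w)=0$, so
$$(f,\chi_hw)=h^2\big(\mathfrak a(u,\chi_hw)-\mathfrak a(\chi_hu,w)\big).$$
On the right, only terms containing $\nabla\chi_h$ remain. The inequalities of Poincaré and Caccioppoli give
$$\|u\|_{L_2(U)}\le C\kappa h\|\nabla u\|_{L_2(U)},\qquad \|\nabla w\|_{L_2(\operatorname{supp}\nabla\chi_h)}\le C(\kappa h)^{-1}\|w\|.$$
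Hence $|(f,w)|\le C(\kappa^{-1}\|u\|_{h,U}+\|f\|_{L_2(U)})\|w\|$. In view of (5.2), the space $\operatorname{ran}1_{(1/4,1]}(H)$ therefore has a subspace $\mathcal F_h$ of codimension $O(h^{1-n})$ such that
$$\|\operatorname{pr}_Zf\|\le Ch^{3r/4}\|f\|\quad\text{for }f\in\mathcal F_h. \tag{5.4}$$

Let $\mathcal F$ be the orthogonal sum of the spaces $\mathcal F_{2^jh}$ with $j\ge0$ and $2^jh\le h_0$, where $h_0$ is small and fixed. Since $n\ge2$, the codimensions can be summed, and
$$\dim\mathcal F\ge N(h^{-2};A_\gamma)-Ch^{1-n}.$$
For $f\in\mathcal F$, let $f'$ be the sum of the components with $j\ge1$, and let $w=\operatorname{pr}_Zf$. When $h_0$ is small enough, summation of (5.4) gives
$$\|w\|\le C\varepsilon\|f\|+\tfrac14\|f'\|.$$
In particular, $\|\operatorname{pr}_Rf\|\ge\frac12\|f\|$ for small $h$.

Consider $B=\min\{H^{-1},2\}-1$, defined by the spectral theorem. We have $\|B\|\le1$, $\|Bf\|^2\le(Bf,f)$ and $\|f'\|^2\le(Bf,f)$. Therefore
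$$(B(f-w),f-w)\ge\tfrac12(Bf,f)-3\|w\|^2\ge-C\varepsilon^2\|f\|^2.$$
Moreover, $(H+bh^2)^{-1}\ge1+B-4bh^2$. So the form of $(A_\gamma+b)^{-1}$ is at least $h^2(1-C\varepsilon^2)$ on the unit sphere of $\operatorname{pr}_R\mathcal F$. This gives
$$n_b\big(h^{-2}(1+C'\varepsilon^2)\big)\ge N(h^{-2};A_\gamma)-Ch^{1-n},$$
and the assertion follows from Theorem 5.2. $\square$

**Theorem 5.5.** *Let $n\ge2$, and let $A$ have $C^r$ coefficients. For every $\alpha\in\mathbb R$,*
$$N_+(t;A_\alpha)-c_At^{n/2}=O(t^{(n-\sigma(r))/2})\quad\text{for }t\to\infty.$$
*In particular, the remainder is $O(t^{(n-1)/2})$ when $r\ge0.97$.*

*Proof.* For $\alpha=0$, (5.3) gives $N_+(t;A_0)=n_0(t)+O(1)$. For $\alpha<0$, (5.3) and the min-max principle place $N_+(t;A_\alpha)$ between $n_0(t)-O(1)$ and $N(t;A_\gamma)$.

Let $\alpha>0$. We can take $t_1=2\alpha$. For $t\ge t_1$, the operator
$$D_t=\operatorname{pr}_ZA_\gamma^{-1}|_Z+\alpha^{-1}-t^{-1}$$
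is at least $1/(2\alpha)$. Thus the nullspace of $A_\alpha^{-1}-t^{-1}$ has the same dimension as that of the Schur complement
$$S_t=\operatorname{pr}_R\big(A_\gamma^{-1}-A_\gamma^{-1}D_t^{-1}\operatorname{pr}_ZA_\gamma^{-1}\big)\big|_R-t^{-1}.$$
Here $S_t+t^{-1}$ is compact, and $S_t$ is norm continuous and strictly increasing in $t$. Hence $N_+(t;A_\alpha)$ differs by a constant from the number of nonnegative eigenvalues of $S_t$.

On $R$, we have in the sense of forms
$$A_\gamma^{-1}-2\alpha A_\gamma^{-2}\le S_t+t^{-1}\le A_\gamma^{-1}.$$
For $\lambda\ge4\alpha$, $\lambda^{-1}-2\alpha\lambda^{-2}\ge(\lambda+4\alpha)^{-1}$. Since $A_\gamma$ has only finitely many eigenvalues below $4\alpha$, we conclude that
$$n_{4\alpha}(t)-O(1)\le N_+(t;A_\alpha)\le n_0(t)+O(1).$$
In all three cases, the result follows from Proposition 5.4 and Theorem 5.2. $\square$

## References

[AGMT10] M. S. Ashbaugh, F. Gesztesy, M. Mitrea and G. Teschl, *Spectral theory for perturbed Krein Laplacians in nonsmooth domains*, Adv. Math. **223** (2010), 1372–1467.

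[BS79] M. S. Birman and M. Z. Solomyak, *Asymptotic properties of the spectrum of differential equations*, J. Soviet Math. **12** (1979), 247–283.

[BI03] M. Bronstein and V. Ivrii, *Sharp spectral asymptotics for operators with irregular coefficients I. Pushing the limits*, Comm. Partial Differential Equations **28** (2003), 83–102.

[CJ10] N. Champagnat and P.-E. Jabin, *Well posedness in any dimension for Hamiltonian flows with non BV force terms*, Comm. Partial Differential Equations **35** (2010), 786–816.

[DM90] B. Dacorogna and J. Moser, *On a partial differential equation involving the Jacobian determinant*, Ann. Inst. H. Poincaré Anal. Non Linéaire **7** (1990), 1–26.

[DL89] R. J. DiPerna and P.-L. Lions, *Global weak solutions of Vlasov–Maxwell systems*, Comm. Pure Appl. Math. **42** (1989), 729–757.

[GLPS88] F. Golse, P.-L. Lions, B. Perthame and R. Sentis, *Regularity of the moments of the solution of a transport equation*, J. Funct. Anal. **76** (1988), 110–125.

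[G83] G. Grubb, *Spectral asymptotics for the "soft" selfadjoint extension of a symmetric elliptic differential operator*, J. Operator Theory **10** (1983), 9–20.

[G12] G. Grubb, *Krein-like extensions and the lower boundedness problem for elliptic operators*, J. Differential Equations **252** (2012), 852–885; arXiv:1002.4549.

[HS97] E. M. Harrell and J. Stubbe, *On trace identities and universal eigenvalue estimates for some partial differential operators*, Trans. Amer. Math. Soc. **349** (1997), 1797–1809.

[H68] L. Hörmander, *The spectral function of an elliptic operator*, Acta Math. **121** (1968), 193–218.

[I00] V. Ivrii, *Sharp spectral asymptotics for operators with irregular coefficients*, Internat. Math. Res. Notices (2000), no. 22, 1155–1166.

[I03] V. Ivrii, *Sharp spectral asymptotics for operators with irregular coefficients II. Domains with boundaries and degenerations*, Comm. Partial Differential Equations **28** (2003), 103–128.

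[KST07] H. Koch, H. F. Smith and D. Tataru, *Sharp $L^q$ bounds on spectral clusters for Hölder metrics*, Math. Res. Lett. **14** (2007), 77–85.

[M24] S. Mikkelsen, *Optimal semiclassical spectral asymptotics for differential operators with non-smooth coefficients*, J. Pseudo-Differ. Oper. Appl. **15** (2024).

[S80] R. Seeley, *An estimate near the boundary for the spectral function of the Laplace operator*, Amer. J. Math. **102** (1980), 869–902.

[Z99] L. Zielinski, *Sharp spectral asymptotics and Weyl formula for elliptic operators with non-smooth coefficients*, Math. Phys. Anal. Geom. **2** (1999), 291–321.

[Z02] L. Zielinski, *Sharp spectral asymptotics and Weyl formula for elliptic operators with non-smooth coefficients II*, Colloq. Math. **92** (2002), 1–18.
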